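\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{cite}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{How to Pair Off a Crowd with a Few Short Announcements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the randomized round complexity of maximal matching in the {\em shared blackboard model}, also called the broadcast congested clique or adaptive distributed sketching. Each vertex of an $n$-vertex graph knows its own neighbors, and in each round it posts $\mathrm{polylog}\,n$ bits for everyone to read. Assadi, Kol and Zhang proved that $\Omega(\log\log n)$ rounds are necessary, while the best known protocols used $O(\log n/\log\log n)$ rounds. We close this gap with an $O(\log\log n)$-round protocol for general graphs. Algorithms of this speed in stronger models collect the subgraph induced by a random set of vertices, which is impossible when every player must be brief. Our protocol collects random walks of length two and three instead. From them it recovers averages over neighborhoods, up to a sparse set of edges that can be handled separately.
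\end{abstract}

\section{Introduction}
\label{sec:intro}

Picture a ballroom just before the music starts. Some pairs of guests are willing to dance together, and each guest knows only his or her own possible partners. The host wants to form couples so that no willing pair is left standing by the wall. The only means of coordination is a notice board. In each round, every guest pins up one short note, and then everybody reads all the notes. A note has room for a few names, whereas a guest may have thousands of possible partners. How many rounds does the host need?

\paragraph{The Shared Blackboard.}
This is the maximal matching problem in the {\em shared blackboard model}. The players are the $n$ vertices of a graph, each edge is known to its two endpoints, and a note has $\mathrm{polylog}\,n$ bits. Random proposals solve the problem in $O(\log n)$ rounds~\cite{II}. Posting several random edges at a time, as in~\cite{LMSV,AGM}, improves this to $O(\log n/\log\log n)$. In the other direction, Assadi, Kol and Zhang~\cite{AKZ} proved a lower bound of $\Omega(\log\log n)$ rounds, which left an exponential gap.

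Nearby models give evidence for both ends of the gap. If the graph is bipartite and only one side may write, then $\Omega(\log n/\log\log n)$ rounds are needed~\cite{BO}. If each player may send a different message to every other player, then $O(\log\log n)$ rounds suffice~\cite{BHH}.

\paragraph{The Cost of Being Brief.}
The doubly logarithmic algorithms for matchings and independent sets~\cite{GGKMR,BHH,ABKNS} share a basic step. They choose a small random set of vertices, gather the edges inside it, and run many iterations of a slow algorithm on this sample. These edges are few in total, but there are polynomially many per sampled vertex. Nobody outside the sample knows any of them. The sampled vertices would therefore have to write long notes, and the other players cannot share the burden.

\paragraph{Results.}
We prove that a maximal matching of any graph can be found in $O(\log\log n)$ rounds, with high probability, with every player posting $O(\log^8 n)$ bits per round (Theorem~\ref{thm:main}). By~\cite{AKZ}, the round complexity at polylogarithmic bandwidth is therefore $\Theta(\log\log n)$. The same protocol gives $2$-approximations for maximum matching and minimum vertex cover. We have not tried to optimize the constants or the exponent $8$, and we make no claim for bandwidth $O(\log n)$.

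The protocol lowers the maximum degree from $\Delta$ to $\Delta^{1-\Omega(1)}$ in a constant number of rounds. Section~\ref{sec:proposals} supplies two elementary tools. The more important one matches all the high-degree vertices of a sparse graph in one round.

Section~\ref{sec:walks} contains the main idea. An edge between two sampled vertices has no outside witness, but a path of length two does. We use this to simulate, in a single round, $\Delta^{1/3}$ steps of any algorithm in which vertices inspect only the ends of random walks of length two and three. If $A$ is the normalized adjacency matrix, such an algorithm can apply $A^2$ and $A^3$ to a vector, though not $A$ itself. It can, however, approximate $Af$ by solving $A^2g=A^3f$. This approximation is good only on average, which is too weak for maximality, since a small dense subgraph could be wrong throughout. We therefore detect where the errors cluster and repeat the computation there. In the end, all remaining errors can be charged to a sparse set of edges.

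Section~\ref{sec:cuts} shows how to post enough edges to round a fractional matching almost without loss. Section~\ref{sec:main} uses the estimates of $Af$ to build a nearly maximal fractional matching, rounds it, and proves the main theorem.

\paragraph{Returning to the Ballroom.}
The host's strategy can now be described informally. A few guests are picked at random as a panel, and the others use their notes to describe short chains of acquaintance between panel members. From these notes, each guest can work out how he or she would fare in a long negotiation. A few more notes turn the outcome into actual couples, after which every unpaired guest has far fewer options. It is essential that both ends of a willing pair may speak: by~\cite{BO}, letting only one side write makes the task exponentially slower.

\section{Related Work}
\label{sec:related}

Ahn, Guha and McGregor~\cite{AGM} showed how useful it is that each edge is known to two players, by computing a spanning forest in one round. Assadi, Kol and Oshman~\cite{AKO} proved that one round does not suffice for maximal matching unless messages have almost $\sqrt n$ bits. Assadi, Kol and Zhang~\cite{AKZ} extended this to many rounds (Fact~\ref{fact:lower}). The one-sided version of the model was introduced by Dobzinski, Nisan and Oren~\cite{DNO}, and its lower bounds were strengthened in~\cite{ANRW,BO}.

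Compressing many rounds of a matching algorithm through vertex sampling goes back to Czumaj et al.~\cite{CLMMOS} and was developed further by Ghaffari et al.~\cite{GGKMR}. Behnezhad, Hajiaghayi and Harris~\cite{BHH} obtained a maximal matching in $O(\log\log n)$ rounds of massively parallel computation and of the unicast congested clique. The closest upper bound to ours is that of Assadi, Behnezhad, Konrad, Naidu and Sundaresan~\cite{ABKNS}, who find an approximate maximum matching with $O(\log\log n)$ rounds of sketches. Their matching need not be maximal, and they bound the total size of the sketches and not the contribution of each vertex.

Several of our ingredients are known. Lemma~\ref{lem:sparse} is a blackboard version of degree reduction in graphs of low arboricity~\cite{BEPS}, and Lemma~\ref{lem:halve} is the filtering method of Lattanzi et al.~\cite{LMSV}. We choose random neighbors by minimum rank, as in~\cite{BCFM}. Lemma~\ref{lem:l2} is a stochastic form of Landweber's iteration~\cite{Landweber}. The doubling rule in Section~\ref{sec:fractional} resembles the desire levels of Ghaffari~\cite{G16}. Finally, Goel, Kapralov and Khanna~\cite{GKK} used sampling by the edge strengths of Bencz\'ur and Karger~\cite{BK} to preserve perfect matchings in regular bipartite graphs. Section~\ref{sec:cuts} adapts that idea to our model.

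\section{Preliminaries}
\label{sec:prelim}

Graphs are simple and undirected. We write $N(v)$ for the neighborhood of $v$, and $\log$ for the logarithm to base $2$. A graph or edge set is {\em $d$-sparse} if every vertex set $X$ spans at most $d|X|$ of its edges. Repeatedly deleting a vertex of minimum degree orders a $d$-sparse graph so that each vertex has at most $2d$ later neighbors.

Let $G=(V,E)$ have maximum degree at most $\Delta$. For $f:V\to\mathbb{R}$, define
\[ (Af)(v)=\frac1\Delta\sum_{u\in N(v)}f(u). \]
The matrix $A$ is symmetric and nonnegative, and its row sums are at most $1$. Its eigenvalues thus lie in $[-1,1]$, and $\sum_v (A^if)(v)\le\sum_v f(v)$ whenever $f\ge0$. For $D\subseteq E$, we define $A_{-D}$ in the same way using only the edges of $E\setminus D$. The Euclidean norm is written $\|\cdot\|$.

Given nonnegative edge weights $x$, we write $x(F)$ for the weight of an edge set $F$, and $x(S,B)$ for the weight between disjoint vertex sets $S$ and $B$. The set of edges leaving $X$ is $\delta X$. The {\em load} of $v$ is $x(\delta\{v\})$, and $x$ is a {\em fractional matching} if no load exceeds $1$.

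Besides Hall's theorem and the Chernoff and Hoeffding bounds, we use two classical results.

\begin{fact}[\cite{MD}]
\label{fact:md}
Suppose a bipartite graph has a matching covering a set $S$ on one side and a matching covering a set $S'$ on the other. Then it has a matching covering $S\cup S'$.
\end{fact}

\begin{fact}[\cite{KS}]
\label{fact:cuts}
Suppose every cut of a weighted graph on at most $n$ vertices has weight at least $\lambda>0$. For each integer $a\ge1$, at most $n^{2a}$ cuts have weight at most $a\lambda$.
\end{fact}

\section{Model and Problem}
\label{sec:model}

We use the model of~\cite{AKZ}. There is one player for each vertex of a graph on $\{1,\dots,n\}$. A player knows $n$, its own name, and the names of its neighbors. In each round, all players simultaneously post a message on a blackboard that everyone can read. The {\em bandwidth} is the maximum length of a message. Randomness is public and local computation is free. The goal is for the final contents of the blackboard, together with the public randomness, to determine a maximal matching.

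An event holds {\em with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, where $c$ is any constant chosen in advance. We use $C$ for sufficiently large constants, assume that $n$ is large, and take union bounds over polynomially many events without comment. Some message lengths are bounded only w.h.p.; an overlong message is truncated and counted as a failure.

Our protocol only ever adds edges to a publicly known matching. When we refer to $G=(V,E)$ below, we mean the graph induced by the vertices that are unmatched when the procedure in question begins. The integer $\Delta\le n$ is a public upper bound on its maximum degree, and $n$ is always the original number of players. We need two results about the model.

\begin{fact}[\cite{AGM}]
\label{fact:agm}
Suppose each player knows its edges in a graph $H$. In one round with bandwidth $O(k\log^4n)$, everyone can learn, w.h.p., forests $F_1,\dots,F_k$ such that $F_i$ is a spanning forest of $H\setminus(F_1\cup\dots\cup F_{i-1})$.
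\end{fact}

\begin{fact}[{\cite[Result 2]{AKZ}}]
\label{fact:lower}
Every $r$-round protocol for maximal matching, deterministic or randomized, has bandwidth $\Omega(n^{1/20^{r+1}})$. In particular, bandwidth $\mathrm{polylog}\,n$ requires $\Omega(\log\log n)$ rounds.
\end{fact}

\section{Degree Reduction with Random Proposals}
\label{sec:proposals}

We first show that in a sparse graph, one round of random proposals disposes of all vertices of high degree.

\begin{lemma}
\label{lem:sparse}
Let $F$ be a $d$-sparse graph, where $d\ge1$ is public and each player knows its edges in $F$. One round with bandwidth $O(\log^2n)$ finds, w.h.p., a matching of $F$ that covers every vertex of $F$-degree at least $16d$.
\end{lemma}
\begin{proof}
Call such a vertex {\em big}. Each big vertex posts $k=C\log n$ proposals to independent, uniformly random $F$-neighbors. It is enough to show that the posted edges contain a suitable matching, as everyone can then select the lexicographically first one.

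For the analysis, order the vertices so that each has at most $2d$ later neighbors. A proposal goes to an earlier vertex with probability at least $7/8$. A vertex receives at most $2dk/(16d)=k/8$ proposals from later vertices in expectation. So w.h.p.\ every big vertex sends at least $k/2$ proposals to earlier vertices, and every vertex receives at most $k/2$ from later ones.

By Hall's theorem, there is an injection $\varphi$ that maps each big vertex to an earlier vertex to which it proposed. The edges $v\varphi(v)$ form vertex-disjoint paths, each ending at a vertex that is not big. Taking alternate edges from the start of each path covers all big vertices.
\end{proof}

The next lemma is slow, and we use it only once the degrees are polylogarithmic.

\begin{lemma}
\label{lem:halve}
Two rounds with bandwidth $O(\log^2 n)$ find, w.h.p., a matching of $G$ whose unmatched vertices induce a graph of maximum degree at most $\Delta/2$.
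\end{lemma}
\begin{proof}
Post each edge independently with probability $\min\{1,C\ln n/\Delta\}$, and take a maximal matching of the posted edges. If this probability is $1$, we are done. Otherwise, a set $X$ that spans more than $\Delta|X|/32$ edges spans no posted edge with probability at most $n^{-C|X|/32}$. By a union bound over $X$, the unmatched vertices induce a $(\Delta/32)$-sparse graph w.h.p. Now apply Lemma~\ref{lem:sparse} to that graph.
\end{proof}

\section{Neighborhood Averages from Random Walks}
\label{sec:walks}

This section defines a class of algorithms that can be run for many steps at the cost of one round. It then shows that these algorithms can approximate $Af$.

Add $\Delta$ {\em dummy} vertices. For $v\in V$, let $N^+(v)$ consist of $N(v)$ and the first $\Delta-|N(v)|$ dummies. For a dummy $v$, let $N^+(v)$ be the set of all dummies. Every function on $V$ is extended by zero to the dummies. Then $(A^if)(v)$ is the expected value of $f$ after $i$ steps of the random walk from $v$ that moves according to $N^+$.

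\begin{definition}
\label{def:walk}
In a {\em walk algorithm}, each $v\in V$ has a state, initially its degree. Dummies have a fixed blank state. In each step, $v$ receives a {\em sample} $(z,u,u')$ with the following distribution: $w$ is uniform in $N^+(v)$, then $z$ is uniform in $N^+(w)$, and then $u,u'$ are independent and uniform in $N^+(z)$. The new state of $v$ is a prescribed function of the step number and the old states of $v,z,u,u'$. Different steps use independent randomness. Within a step, the samples of different vertices may be arbitrarily correlated.
\end{definition}

Note that the update may not use the state of the neighbor $w$.

\subsection{Simulating a Walk Algorithm}

\begin{theorem}
\label{thm:simulate}
Let $\Delta\ge\log^{10}n$ and $T\le\Delta^{1/3}$. Any $T$-step walk algorithm can be executed in one round with bandwidth $O(\log^2n)$, in the sense that w.h.p.\ each player learns all of its own states.
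\end{theorem}
\begin{proof}
We draw the samples so that they consist of a few special vertices, and we arrange for everyone to learn the samples of those vertices.

\paragraph{Step \#1: Define the Samples.}
For each step $t$, use public randomness to make the following independent choices, for real and dummy vertices alike. Put each vertex in a set $R_t$ with probability $1/T$. Give each ordered pair a rank $\pi_t(v,w)$, and give each vertex three ranks $a_t(v),b_t(v),b'_t(v)$. All ranks are uniform in $[0,1]$.

In step $t$, vertex $v$ takes $w$ to be the minimizer of $\pi_t(v,\cdot)$ over $N^+(v)\cap R_t$, or over $N^+(v)$ if that intersection is empty. It takes $z$ to be the minimizer of $a_t$ over $N^+(w)$. It takes $u$ and $u'$ to be the minimizers of $b_t$ and $b'_t$ over $N^+(z)$. By symmetry and independence, these samples satisfy Definition~\ref{def:walk}.

Let $q=C\ln n/\Delta$, and note that $Tq\le1$. A vertex is a {\em landmark} if one of its $3T$ vertex ranks is at most $q$. Since $(1-q)^\Delta\le n^{-C}$, w.h.p.\ the following hold for all $t$ and $v$:
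\begin{itemize}
\item each of $a_t,b_t,b'_t$ has minimum at most $q$ on $N^+(v)$;
\item some $w\in N^+(v)\cap R_t$ has $\pi_t(v,w)\le Tq$.
\end{itemize}
We assume both. In particular, every sample consists of landmarks.

\paragraph{Step \#2: Post the Messages.}
Each player $w$ posts:
\begin{enumerate}
\item its degree;
\item for each $t$ with $w\in R_t$, the minimizer of $a_t$ over $N^+(w)$;
\item for each $t$ with $a_t(w)\le q$, the minimizers of $b_t$ and $b'_t$ over $N^+(w)$;
\item each pair $(t,v)$ such that $w\in R_t$, $v\in N(w)$ is a landmark, and $\pi_t(v,w)\le Tq$.
\end{enumerate}
Items 2 and 3 each have at most one entry in expectation, and so $O(\log n)$ entries w.h.p. Also, w.h.p.\ $w$ has $O(T\log n)$ landmark neighbors. Fix sets $R_t$ and vertex ranks for which these bounds hold. The number of entries in item 4 is then a sum of independent indicators with mean
\[ O(\log n\cdot T\log n\cdot Tq)=O(T^2\log^3n/\Delta)=O(1). \]
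Hence every message has $O(\log^2n)$ bits w.h.p.

\paragraph{Step \#3: Recover the States.}
The degrees are now public, so everyone knows the dummies in each set $N^+(v)$. Consider a landmark $v\in V$ and a step $t$. By item 4, everyone knows all $w\in N^+(v)\cap R_t$ with $\pi_t(v,w)\le Tq$, and hence knows the vertex $w$ that $v$ takes. Item 2 then gives $z$, and item 3 gives $u$ and $u'$. (Moves out of a dummy depend only on public information.)

So the samples of all landmarks are public. These samples consist of landmarks, and by induction on $t$ all states of all landmarks are public. Any other player finds its vertex $w$ from its own input, reads $z,u,u'$ from the blackboard, and computes its own states in order.
\end{proof}

\subsection{Estimating One Step from Two and Three}

Our next goal is the following theorem, which gives a walk algorithm the access to neighbors that it appears to lack.

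\begin{theorem}
\label{thm:estimate}
Let $1/\eps\ge2$ be an integer, and suppose each state in a walk algorithm contains a value $f(v)\in[0,1]$. In $O(\eps^{-24}\log^2n)$ further steps, each vertex can compute an estimate $\hat g(v)\ge0$ and an $O(\log n)$-bit tag. The execution defines a set $D\subseteq E$ such that, w.h.p.:
\begin{enumerate}
\item[(a)] $D$ is $O(\eps\Delta\log n)$-sparse;
\item[(b)] $\hat g(v)\ge(A_{-D}f)(v)-\eps$ for every $v$;
\item[(c)] $\hat g(v)\le(Af)(v)+\eps$ for every $v$ that has an edge outside $D$.
\end{enumerate}
Once $f$ and the tags are on the blackboard, one more bit from each player tells every player which of its edges are in $D$.
\end{theorem}

We start with an estimate that is accurate on average. What matters is that its total error is proportional to $\|f\|^2$, and not to $n$.

\begin{lemma}
\label{lem:l2}
For every integer $\kappa\ge14$, a walk algorithm whose states contain $f:V\to[0,1]$ can compute, in $\kappa^3$ steps, a function $g:V\to[0,1]$ with $\Ex\|g-Af\|^2\le15\|f\|^2/\kappa$.
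\end{lemma}
\begin{proof}
Let $\eta=\kappa^{-2}$ and $g_0=0$. On receiving the sample $(z,u,u')$, vertex $v$ sets
\[ g_{t+1}(v)=g_t(v)+\eta\,\big(f(u)-g_t(z)\big). \]
Write $e_t=g_t-Af$. Given the past, the mean of the increment is $\eta(A^3f-A^2g_t)=-\eta A^2e_t$. Hence $e_{t+1}=(I-\eta A^2)e_t+\xi_t$, where $\xi_t$ has conditional mean zero. Bounding the variance of each coordinate by its second moment gives
\[ \Ex\|\xi_t\|^2\le2\eta^2\,\Ex\sum_v\Big((A^3f^2)(v)+(A^2g_t^2)(v)\Big)\le2\eta^2\big(\|f\|^2+\Ex\|g_t\|^2\big). \]
This needs no independence between vertices. Now unroll the recursion. The cross terms have mean zero, and $I-\eta A^2$ has operator norm at most $1$, so
\begin{equation}
\label{eq:unroll}
\Ex\|e_t\|^2\le\|(I-\eta A^2)^tAf\|^2+\sum_{s<t}\Ex\|\xi_s\|^2 .
\end{equation}

We claim that $\Ex\|e_t\|^2\le2\|f\|^2$ for all $t\le\kappa^3$. If this holds for all $s<t$, then $\Ex\|g_s\|^2\le6\|f\|^2$, and so $\Ex\|\xi_s\|^2\le14\eta^2\|f\|^2$. The sum in~\eqref{eq:unroll} is then at most $14\|f\|^2/\kappa$. The first term is at most $\|f\|^2$, and the claim follows by induction.

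For $t=\kappa^3$, the first term is in fact at most $\|f\|^2/\kappa$, because each eigenvalue $y\in[0,1]$ of $A^2$ satisfies $y(1-\eta y)^{2t}\le y\exp(-2\kappa y)\le1/\kappa$. Thus $\Ex\|e_t\|^2\le15\|f\|^2/\kappa$. Finally, truncate each value to $[0,1]$, which can only decrease the error.
\end{proof}

To locate the errors, we use the fact that a short walk is likely to stay inside a dense subgraph. For sets $S,B\subseteq V$, not necessarily disjoint, let $E(S,B)$ be the set of edges $vw$ with $v\in S$ and $w\in B$.

\begin{lemma}
\label{lem:dense}
If $E(S,B)$ is not $2\eps\Delta$-sparse, then some $v\in S$ has $(A^2\one_S)(v)\ge\eps^2$, and some $w\in B$ has $(A^3\one_S)(w)\ge\eps^3$.
\end{lemma}
\begin{proof}
Suppose $X$ spans more than $2\eps\Delta|X|$ of these edges. The bipartite graph on disjoint copies of $X\cap S$ and $X\cap B$ then has more than $\eps\Delta$ edges per vertex. Repeatedly delete its vertices of degree at most $\eps\Delta$. This leaves nonempty sets $S'\subseteq S$ and $B'\subseteq B$ such that each vertex of either set has more than $\eps\Delta$ neighbors in the other. A walk that starts in $S'$ or $B'$ alternates between them for $i$ steps with probability at least $\eps^i$.
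\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:estimate}).]
Let $\theta=\eps^4/4$, $\kappa=30/\theta^2$ and $J=\lceil C\log n\rceil$. We work in levels $j=0,\dots,J-1$. At level $j$, a set $U_j$ holds the vertices that still need an estimate, and a set $W_j$ holds the vertices whose values are still counted. Initially $U_0=W_0=V$.

\paragraph{Step \#1: Run One Level.}
Level $j$ has three parts.
\begin{enumerate}
\item Apply Lemma~\ref{lem:l2} to $f_j=f\one_{W_j}$, and call the result $g_j$. Let $\psi_j=(g_j-Af_j)^2$ be its squared error at each vertex.
\item Each $v$ estimates $(A^2\psi_j)(v)$. Let $U_{j+1}$ be the set of $v\in U_j$ whose estimate is at least $2\theta$.
\item Each $v$ estimates $(A^3\one_{U_{j+1}})(v)$. Let $W_{j+1}$ be the set of $v\in V$ whose estimate is at least $2\theta$.
\end{enumerate}
For part 2, the product $(g_j(z)-f_j(u))(g_j(z)-f_j(u'))$ lies in $[-1,1]$ and has mean $\psi_j(z)$ given $z$. Its overall mean is thus $(A^2\psi_j)(v)$. For part 3, we use $\one_{U_{j+1}}(u)$. In each case we average over $O(\theta^{-2}\log n)$ steps, so that w.h.p.\ all estimates have additive error at most $\theta$. All levels together take $O(\eps^{-24}\log^2n)$ steps.

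\paragraph{Step \#2: Show that the Levels Shrink.}
When the estimates are accurate, $A^2\psi_j\ge\theta$ on $U_{j+1}$, and $A^3\one_{U_{j+1}}\ge\theta$ on $W_{j+1}$. Hence
\[ |U_{j+1}|\le\theta^{-1}\sum_v\psi_j(v) \qquad\text{and}\qquad |W_{j+1}|\le\theta^{-1}|U_{j+1}|. \]
Given the earlier levels, Lemma~\ref{lem:l2} bounds the expectation of $\sum_v\psi_j(v)$ by $15|W_j|/\kappa=\theta^2|W_j|/2$. So both $\Ex|U_{j+1}|$ and $\Ex|W_{j+1}|$ are at most $\Ex|W_j|/2+n^{-C}$, where the last term accounts for inaccurate estimates. By Markov's inequality, $U_J=\emptyset$ w.h.p.

Each $v$ then has a unique level $\ell(v)=j$ with $v\in U_j\setminus U_{j+1}$. Set $\hat g(v)=g_{\ell(v)}(v)$. The tag of $v$ records $\ell(v)$ and which sets $W_j$ contain $v$.

\paragraph{Step \#3: Charge the Errors to Edges.}
Call $v$ {\em faulty} if $\psi_{\ell(v)}(v)>\eps^2$, and let $Q_j$ be the set of faulty vertices of level $j$. Define
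\[ D=\bigcup_{j<J}\Big(E(U_j,V\setminus W_j)\cup E(Q_j,V)\Big). \]
Every $w\notin W_j$ has $(A^3\one_{U_j})(w)\le3\theta<\eps^3$. Every $v\in Q_j$ lies in $U_j\setminus U_{j+1}$, so
\[ \eps^2(A^2\one_{Q_j})(v)\le(A^2\psi_j)(v)\le3\theta<\eps^4. \]
By Lemma~\ref{lem:dense}, each of the $2J$ sets in the union is $2\eps\Delta$-sparse. This proves (a).

If $v$ is faulty, then all its edges are in $D$, so (b) is trivial and (c) does not apply. Otherwise, let $j=\ell(v)$. Then $\hat g(v)$ is within $\eps$ of $(Af_j)(v)$. All edges from $v$ to $V\setminus W_j$ are in $D$, so
\[ (A_{-D}f)(v)\le(Af_j)(v)\le(Af)(v). \]
This proves (b) and (c).

Finally, given $f$ and the tags, player $v$ can compute $(Af_{\ell(v)})(v)$ exactly and post whether it is faulty. These bits and the tags determine which edges lie in $D$.
\end{proof}

\section{Finding Edges Across Cuts}
\label{sec:cuts}

We will need to round a fractional matching while losing only a $\Delta^{-\Omega(1)}$ fraction of the vertices. Sampling edges in proportion to their weights is too crude for this, because it can miss light cuts. The following lemma provides the edges that Hall's condition will require.

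\begin{lemma}
\label{lem:hit}
Consider a bipartite graph on the players, with sides $L$ and $R$, whose edges have weights $x_e\in[n^{-2},1]$ known to their endpoints. For a vertex set $X$, let $F_X$ be the set of edges between $L\cap X$ and $R\setminus X$. In one round with bandwidth $O(\log^8n)$, everyone can learn a subgraph $H$ that, w.h.p., contains an edge of $F_X$ for every $X$ with $x(F_X)\ge x(\delta X)/3>0$.
\end{lemma}
\begin{proof}
Let $\rho=C\log^2n$, and let $j$ range over the integers from $-\lceil2\log n\rceil$ to $\lceil\log n\rceil$. There are at most $4\log n$ of them. For each $j$, use public randomness to put each edge $e$ in a graph $H_j$ independently with probability $\min\{1,\rho x_e/2^j\}$. Apply Fact~\ref{fact:agm} to each $H_j$ with $k=\lceil48\rho\ln n\rceil$, and let $H$ be the union of all the forests. The bandwidth is $O(\log^8n)$.

For the analysis, let $\mathcal P_j$ be the partition of the vertices into maximal sets that induce a subgraph whose cuts all have weight at least $2^j$. Singletons count as such sets. The union of $s\ge2$ parts has a cut of weight less than $2^j$, and this cut splits no part. By induction, the edges between any $s$ parts weigh at most $2^j(s-1)$ in total. Let $E_j$ be the set of edges that lie inside a part of $\mathcal P_j$ but not inside a part of $\mathcal P_{j+1}$. These sets partition the edges.

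\paragraph{Step \#1: Recover All of $H_j\cap E_j$.}
Call an edge of $H_j$ {\em crossing} if it joins two parts of $\mathcal P_{j+1}$. By the bound above, these parts can be ordered so that each sends weight at most $2^{j+2}$ to later parts. Each part therefore has at most $4\rho$ crossing edges to later parts in expectation, and at most $8\rho$ w.h.p.

Suppose that after some forests have been removed, the remaining crossing edges touch $s$ parts. There are at most $8\rho s$ such edges. The next forest contains a crossing edge at each of these $s$ parts, so it removes at least $s/2$ of them. Each forest thus removes at least a $1/(16\rho)$ fraction of the remaining crossing edges, and after $k$ forests none is left. Hence $H_j\cap E_j\subseteq H$.

\paragraph{Step \#2: Take a Union Bound over Cuts.}
Fix $X$ as in the statement. Some $j$ satisfies $x(F_X\cap E_j)\ge x(\delta X)/(12\log n)>0$. The set $F_X\cap E_j$ is determined by the intersections of $X$ with the parts of $\mathcal P_j$ that it splits. Let the cuts inside these parts have weights $\alpha_12^j,\alpha_22^j,\dots$, where each $\alpha_i\ge1$. Put $a=\sum_i\lceil\alpha_i\rceil\ge1$. Then $x(\delta X)\ge a2^j/2$, so $H_j$ misses $F_X\cap E_j$ with probability at most
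\[ \exp\big(-\rho\,x(F_X\cap E_j)/2^j\big)\le\exp\big(-\rho a/(24\log n)\big). \]

By Fact~\ref{fact:cuts}, there are at most $2n\cdot n^{2b}\le n^{4b}$ ways to choose a part and one side of a cut in it with $\lceil\alpha_i\rceil=b$. The integer $a$ has at most $2^a$ compositions. So for given $j$ and $a$, at most $n^{5a}$ sets $F_X\cap E_j$ arise. For large $C$, a union bound over $j$, $a$ and these sets shows that w.h.p.\ none of them is missed. Step \#1 completes the proof.
\end{proof}

\section{Maximal Matching in $O(\log\log n)$ Rounds}
\label{sec:main}

We now have the tools for our main result.

\begin{theorem}
\label{thm:main}
There is a shared blackboard protocol with bandwidth $O(\log^8n)$ that finds a maximal matching of any $n$-vertex graph in $O(\log\log n)$ rounds, w.h.p. The number of rounds is optimal up to a constant factor among protocols with polylogarithmic bandwidth.
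\end{theorem}

Most of the work lies in a single {\em phase}, which lowers the maximum degree polynomially. Section~\ref{sec:fractional} builds the fractional matching used in a phase. Section~\ref{sec:round} rounds it and then iterates. While describing a phase, we assume $\Delta\ge(\log n)^{33000}$ and fix
\[ h=\Big\lfloor\frac{\log\Delta}{11000}\Big\rfloor,\qquad K=2^h,\qquad m=67h,\qquad P=K^{67},\qquad \gamma=K^{-137},\qquad \eps=K^{-141}. \]
Then $K\ge\frac12\log^3n$, $m\le K$, and $K^{11000}\le\Delta$.

\subsection{Fractional Matching Analysis}
\label{sec:fractional}

Given a set $D\subseteq E$ and a fractional matching, call a vertex {\em heavy} if it has at least $\gamma\Delta$ edges in $D$. Call it {\em saturated} if its load is at least $1-2/K$.

\begin{lemma}
\label{lem:fractional}
Three rounds with bandwidth $O(\log^2n)$ produce, w.h.p., a set $D\subseteq E$ and a fractional matching $x$ with the following properties. Each player knows the weights of its edges and which of them are in $D$, and:
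\begin{enumerate}
\item[(a)] $D$ is $K^{-139}\Delta$-sparse;
\item[(b)] every nonzero weight lies in $[n^{-2},K^{135}/\Delta]$;
\item[(c)] the vertices that are neither heavy nor saturated induce a subgraph of $G$ of maximum degree at most $\Delta/K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each vertex keeps a {\em rate} $p_i(v)$, an estimate $s_i(v)$ of $(Ap_i)(v)$, and a {\em remaining capacity} $r_i(v)$. It doubles its rate whenever its capacity allows.

\paragraph{Step \#1: Define the Process.}
Start with $p_0=1/2$, $r_0=1$ and $s_0=Ap_0+P\eps$. These depend only on the degree. For $i=1,\dots,m$, each vertex does the following.
\begin{enumerate}
\item Let $p_i$ be the largest power of two that is at most $\min\{2p_{i-1},\,r_{i-1}/(4s_{i-1})\}$.
\item Apply Theorem~\ref{thm:estimate} to $f=p_i/P$, obtaining $\hat g$ and an edge set $D_i$. Let $s_i$ be the point of the interval $[s_{i-1}/4,\,2s_{i-1}]$ closest to $P(\hat g+\eps)$.
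\item Let $r_i=r_{i-1}-p_is_i$.
\end{enumerate}
The theorem applies because $p_i\le2^m=P$. We claim that at every vertex
\begin{equation}
\label{eq:inv}
0<p_is_i\le r_i \quad(i\ge0) \qquad\text{and}\qquad p_{i-1}/4\le p_i\le2p_{i-1}\quad(i\ge1).
\end{equation}
The first statement holds for $i=0$. If it holds for $i-1$, then $r_{i-1}/(4s_{i-1})\ge p_{i-1}/4$, which gives the second statement for $i$. Also $p_is_i\le2p_is_{i-1}\le r_{i-1}/2$, which gives the first.

The whole process is a walk algorithm with $O(m\eps^{-24}\log^2n)\le K^{3400}\le\Delta^{1/3}$ steps, so Theorem~\ref{thm:simulate} executes it in one round. In the second round, the players post their rates and tags. In the third, they post the bits that identify each $D_i$. Let $D=\bigcup_iD_i$. Put $x_{uv}=0$ for $uv\in D$, and
\[ x_{uv}=\frac1\Delta\sum_{i=1}^mp_i(u)p_i(v)\qquad\text{for }uv\in E\setminus D. \]
The set $D$ is $O(m\eps\Delta\log n)$-sparse, and this bound is at most $K^2\eps\Delta$, which proves (a). Every nonzero weight is at most $mP^2/\Delta$. It is at least $1/(64\Delta)$, since $p_1\ge1/8$. This proves (b).

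\paragraph{Step \#2: Bound the Loads.}
The load of $v$ is $\sum_{i=1}^mp_i(v)(A_{-D}p_i)(v)$. We first show by induction that $s_i\ge A_{-D}p_i$ at every vertex. This is clear for $i=0$. For $i\ge1$, we have $s_i\ge\min\{P(\hat g+\eps),2s_{i-1}\}$. The first term is at least $A_{-D}p_i$ by Theorem~\ref{thm:estimate}(b), and the second is too because $p_i\le2p_{i-1}$. So each load is at most $\sum_{i=1}^mp_is_i=1-r_m\le1$, and $x$ is a fractional matching.

Now suppose $v$ has an edge outside $D$. We show by induction that $s_i\le Ap_i+2P\eps$ at $v$. This is again clear for $i=0$. For $i\ge1$, we have $s_i\le\max\{P(\hat g+\eps),s_{i-1}/4\}$. Theorem~\ref{thm:estimate}(c) bounds the first term, and $p_i\ge p_{i-1}/4$ bounds the second. If $v$ is also not heavy, then $Ap_i\le A_{-D}p_i+P\gamma$ at $v$. Its load is therefore at least
\begin{equation}
\label{eq:load}
1-r_m(v)-mP^2(2\eps+\gamma)\ge1-r_m(v)-1/K.
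\end{equation}

\paragraph{Step \#3: Bound the Remaining Degrees.}
Consider an iteration in which $v$ does not double its rate. Then $p_i>r_{i-1}/(8s_{i-1})$. Since $s_i\ge s_{i-1}/4$, we get $r_i\le(31/32)r_{i-1}$. As $(31/32)^{22}<1/2$, a vertex with $r_m>1/K$ has $b<22h$ such iterations. By~\eqref{eq:inv}, its final rate satisfies
\[ p_m\ge\tfrac12\cdot2^{m-b}\cdot4^{-b}\ge K. \]
At such a vertex, $A_{-D}p_m\le s_m\le1/p_m\le1/K$. So at most $\Delta/K^2$ of its edges outside $D$ lead to vertices with $r_m>1/K$.

Let $Y$ be the set of vertices that are neither heavy nor saturated. If an edge outside $D$ joins two vertices of $Y$, then both have $r_m>1/K$ by~\eqref{eq:load}. Each vertex of $Y$ thus has at most $\Delta/K^2+\gamma\Delta\le\Delta/K$ neighbors in $Y$, which proves (c).
\end{proof}

\subsection{Rounding the Fractional Matching and Proving Theorem~\ref{thm:main}}
\label{sec:round}

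To complete a phase, we match all heavy vertices and nearly all saturated ones. The saturated vertices that we are allowed to miss are chosen at random in advance, so they cannot cluster in any neighborhood.

\begin{lemma}
\label{lem:phase}
If $\Delta\ge(\log n)^{33000}$, then six rounds with bandwidth $O(\log^8n)$ find, w.h.p., a matching of $G$ whose unmatched vertices induce a graph of maximum degree at most $\Delta^{1-1/12000}$.
\end{lemma}
\begin{proof}
Use the first three rounds to obtain $D$ and $x$ from Lemma~\ref{lem:fractional}.

\paragraph{Step \#1: Assign Random Roles.}
Let $\beta=8/K$ and $\alpha=(1-3\beta)/2$. With fresh public randomness, place each vertex independently in one of five sets $L_1,R_1,L_2,R_2,Z$, with probabilities $\alpha,\alpha,\beta,\beta,\beta$ respectively. Put $L=L_1\cup L_2$ and $R=R_1\cup R_2$. We will match all saturated vertices in $L_1\cup R_1$. The vertices of $L_2\cup R_2$ provide slack, and $Z$ is reserved for the heavy vertices.

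The squared weights at any vertex sum to at most $K^{135}/\Delta$. By Hoeffding's inequality, w.h.p.\ each of the quantities $x(v,R)$ and $x(v,L_1)+\frac12x(v,L_2)$ is within $1/K$ of its mean. Here $x(v,S)$ is the weight of the edges from $v$ to $S$. Let $\mu=\alpha+3\beta/4$. Since $\alpha+\beta\le1/2$ and $2/K=\beta/4$, we obtain
\begin{align}
x(v,R)&\ge(\alpha+\beta)(1-2/K)-1/K\ge\mu &&\text{for every saturated }v,\label{eq:left}\\
x(v,L_1)+\tfrac12x(v,L_2)&\le\alpha+\beta/2+1/K\le\mu &&\text{for every }v.\label{eq:right}
\end{align}
The same bounds hold with $L$ and $R$ exchanged. In addition, w.h.p.\ every vertex has at most $25\Delta/K$ neighbors in $L_2\cup R_2\cup Z$, and every heavy vertex has at least $\beta\gamma\Delta/2=4K^{-138}\Delta$ edges of $D$ leading to $Z$.

\paragraph{Step \#2: Match the Saturated Vertices in $L_1\cup R_1$.}
In the fourth round, each player posts whether it is saturated. In the same round, apply Lemma~\ref{lem:hit} to the edges of positive weight between $L$ and $R$, obtaining a public graph $H$.

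We check Hall's condition in $H$. Let $S\subseteq L_1$ be a set of saturated vertices, and let $B\subseteq R$ satisfy $|B|<|S|$. Summing~\eqref{eq:left} over $S$ and~\eqref{eq:right} over $B$ gives
\[ x(S,R)\ge\mu|S| \qquad\text{and}\qquad x(S,B)+\tfrac12x(L\setminus S,B)\le\mu|B|. \]
Subtracting, we get $x(S,R\setminus B)\ge\mu+\frac12x(L\setminus S,B)$. For $X=S\cup B$, we have $x(F_X)=x(S,R\setminus B)$ and $x(\delta X)=x(F_X)+x(L\setminus S,B)$. Hence $x(F_X)\ge x(\delta X)/3>0$, and $H$ has an edge from $S$ to $R\setminus B$.

It follows that $H$ has a matching covering the saturated vertices of $L_1$. For $R_1$, exchange the sides in this argument and take $X=(L\cup R)\setminus(S\cup B)$. By Fact~\ref{fact:md}, one matching of $H$ covers both sets, and the players adopt the first such matching.

\paragraph{Step \#3: Match the Heavy Vertices.}
No vertex of $Z$ has been matched. Consider the edges of $D$ between unmatched vertices. They form a $K^{-139}\Delta$-sparse graph in which every unmatched heavy vertex has degree at least $4K^{-138}\Delta\ge16K^{-139}\Delta$. In the fifth round, Lemma~\ref{lem:sparse} matches all these vertices.

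\paragraph{Step \#4: Remove the Remaining High Degrees.}
Each unmatched vertex now lies in $L_2\cup R_2\cup Z$, or is neither heavy nor saturated. Let $X$ be a set of unmatched vertices. By Step \#1, at most $25\Delta|X|/K$ of the edges that it spans have an endpoint in $L_2\cup R_2\cup Z$. By Lemma~\ref{lem:fractional}(c), it spans at most $\Delta|X|/K$ other edges. So the unmatched vertices induce a $(26\Delta/K)$-sparse graph.

In the sixth round, apply Lemma~\ref{lem:sparse} to this graph. The maximum degree drops below $416\Delta/K$. Since $K\ge\frac12\Delta^{1/11000}$ and $\Delta$ is large, this is at most $\Delta^{1-1/12000}$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main}).]
Start with the empty matching and $\Delta=n$. While $\Delta\ge(\log n)^{33000}$, apply Lemma~\ref{lem:phase} to the unmatched vertices, and replace $\Delta$ by $\lfloor\Delta^{1-1/12000}\rfloor$. Each phase shrinks $\log\Delta$ by a constant factor, so there are $O(\log\log n)$ phases.

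At this point $\log\Delta=O(\log\log n)$. Hence $O(\log\log n)$ applications of Lemma~\ref{lem:halve} bring the maximum degree below $1$. No edge then joins two unmatched vertices, so the matching is maximal. Every call uses fresh randomness and succeeds w.h.p.\ given the success of the earlier calls, so the whole protocol succeeds w.h.p. The matching lower bound is Fact~\ref{fact:lower}.
\end{proof}

\end{document}
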